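\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\K}{K\"ahler }
\newcommand{\KR}{K\"ahler-Ricci }
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ijb}{{i\bar j}}
\newcommand{\e}{\epsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Existence time and uniqueness for K\"ahler-Ricci flow]{Existence time and uniqueness for complete K\"ahler-Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M^n,h_0)$ be a complete \K manifold with bounded curvature and with holomorphic sectional curvature at most $H\ge0$. We show that every \K metric $g_0\ge ah_0$ has a complete \KR flow for time at least $2a/((n+1)H)$. No upper bound and no curvature bound is imposed on $g_0$, and equality holds on projective space. The existence time $aT_{h_0}$, known when $g_0$ is equivalent to $h_0$, persists if $g_0$ has uniformly bounded local potentials, but it fails in general. We also prove that on any complex manifold a complete \KR flow is determined by its initial data, which may be any closed positive current.
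\end{abstract}

\maketitle

\section{Introduction}

This paper asks how long the \KR flow can be run when the initial metric is controlled only from below, and whether the resulting flow is unique. On a connected complex manifold $M^n$, the flow starting from a \K metric $g_0$ is
\begin{equation}\label{krf}
\frac{\partial g_\ijb}{\partial t}=-R_\ijb,\qquad g(0)=g_0 .
\end{equation}
A solution is always a smooth family of \K metrics for the given complex structure. We call it \emph{complete} if $g(t)$ is complete for every $t>0$.

A complete \K metric $h_0$ with bounded curvature has a bounded curvature solution by Shi \cite{Shi}, and the maximal time $T_{h_0}$ of that solution was characterized by Lott-Zhang \cite{LZ}. From this Chau-Li-Tam \cite{CLT} deduced that
\begin{equation}\label{old}
ah_0\le g_0\le bh_0\quad\Longrightarrow\quad T_{g_0}\ge aT_{h_0}
\end{equation}
when $g_0$ has bounded curvature. Chau-Lee \cite[Theorem 1.1]{CL} removed the curvature assumption on $g_0$. Without the upper bound they obtained a short time solution if $g_0$ is a $C^2_\loc$ limit of \K metrics $g_j$ with $ah_0\le g_j\le b_jh_0$ \cite[Theorem 1.2]{CL}. Since \K forms cannot be cut off, there is no general way to produce such a sequence.

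We remove the upper bound altogether. Let $T^*_{g_0}$ be the supremum of the $T$ for which \eqref{krf} has a complete solution on $M\times[0,T)$. Let $H\ge0$ be an upper bound for the holomorphic sectional curvature of $h_0$, normalized as in Theorem \ref{a-schwarz}. We prove that for every \K metric $g_0$
\begin{equation}\label{new1}
g_0\ge ah_0\quad\Longrightarrow\quad T^*_{g_0}\ge\frac{2a}{(n+1)H},
\end{equation}
together with a lower bound for $g(t)$ that is independent of $g_0$ (see Theorem \ref{t-time}). In particular \emph{the flow exists for all time if $H=0$}. The manifold may be compact, and equality holds on $\mathbb{CP}^n$. Earlier existence results in terms of holomorphic sectional curvature include \cite{HLTT,Zh}. We also prove that
\begin{equation}\label{new2}
g_0\ge ah_0,\ \ g_0\text{ has uniformly bounded local potentials}\quad\Longrightarrow\quad T^*_{g_0}\ge aT_{h_0},
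\end{equation}
with bounded curvature for $t>0$. This contains \eqref{old} and its extension in \cite{CL}. One would like to drop the second hypothesis in \eqref{new2}, but \emph{the resulting statement is false}: for each $n\ge3$ we give an explicit example with
\begin{equation}\label{new3}
g_0\ge h_0,\qquad T_{h_0}=\infty,\qquad T^*_{g_0}\le1
\end{equation}
(see Theorem \ref{t-example}).

The example rests on a comparison principle which needs no hypothesis other than completeness. It gives the following (see Theorem \ref{t-unique}):
\begin{equation}\label{new4}
\text{\emph{two complete \KR flows with the same initial data coincide.}}
\end{equation}
Here $M$ is arbitrary, and the initial data may be incomplete, or merely a closed positive current attained weakly. For $n=1$ this is due to Topping \cite{Top} for smooth metrics and to Topping-Yin \cite{ToY} for nonatomic measures. For currents on compact manifolds see Di Nezza-Lu \cite{DL}. On noncompact manifolds of higher dimension, uniqueness is known under curvature bounds on the solutions \cite{CZ,Lee}, or under assumptions on the initial metric \cite{Chen,HP1,HP2}. The closest result is that of Huang-Peng \cite{HP1}. They treat the Chern-Ricci flow, and assume that $g_0$ is dominated by a complete metric with Ricci curvature bounded below and satisfies a positivity condition of Lott-Zhang type. In \cite{HP2} they treat Riemannian Ricci flows whose initial metric has Ricci curvature and injectivity radius bounded below. We make no claim about Ricci flows that are not K\"ahler.

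For \eqref{new4} we use the localized maximum principle of Chen \cite{Chen}, as \cite{HP1} does, and the time rescaling familiar from B\'enilan-Crandall \cite{BC}. The new point is to average a subsolution over its rescalings. This produces an exponential absorption term, which makes growth conditions unnecessary. For \eqref{new1} we run complete flows on coordinate balls for a time $\tau$, patch their potentials by a regularized maximum in the manner of Richberg, and repeat. The local potentials agree to order $\tau^2$, however large $g_0$ is. The constant in \eqref{new1} comes from comparison with a twisted flow. Twisted flows were combined with Royden type inequalities in \cite{ChuLT}.

Two questions remain open here. We do not know whether \eqref{new3} can occur when $n=2$. We also do not know the best constant in \eqref{new1} for noncompact $M$, although $\mathbb{CP}^{n-1}\times\C$ shows that $n+1$ cannot be replaced by anything smaller than $n$.

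We prove the comparison principle and \eqref{new4} in \S2. Short time existence is established in \S3.1, the estimates \eqref{new1} and \eqref{new2} in \S3.2, and \eqref{new3} in \S3.3. In \S4 the existence results are extended to singular and incomplete initial data. The known results that we quote are stated in the Appendix.

\section{comparison and uniqueness}

For a family of \K forms $\omega(t)$ we write $\Box=\partial_t-g^\ijb\partial_i\partial_{\bar j}$ and $R=\tr_\omega\Ric(\omega)$. Given smooth closed real $(1,1)$-forms $\sigma,\chi$ and a smooth volume form $\Omega$, consider
\begin{equation}\label{ma}
\dot\phi=\log\frac{\omega_\phi^n}{\Omega},\qquad \omega_\phi:=\sigma+t\chi+\ddb\phi>0 .
\end{equation}

\begin{defn}
A smooth function $\phi$ with $\omega_\phi>0$ is a \emph{subsolution} of \eqref{ma} if $\dot\phi\le\log(\omega_\phi^n/\Omega)$, and a \emph{supersolution} if $\dot\phi\ge\log(\omega_\phi^n/\Omega)$.
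\end{defn}

If $\phi$ solves \eqref{ma}, then $\partial_t\omega_\phi=-\Ric(\omega_\phi)+\Ric(\Omega)+\chi$. Conversely, a solution $\omega(t)$ of this flow with $\omega(0)=\sigma$ equals $\omega_u$, where $u=\int_0^t\log(\omega^n/\Omega)$ solves \eqref{ma}.

In this section $\chi=-\Ric(\Omega)$, so that the flow is the \KR flow and $\ddot\phi=-R$. If the flow is complete on $(s,t]$, then $R\ge-n/(t'-s)$ at each time $t'\in(s,t]$ by Theorem \ref{a-perelman}. Integrating once and then twice gives
\begin{gather}
\dot\phi(s+r(t-s))\ge\dot\phi(t)+n\log r\qquad(0<r\le1),\label{conc1}\\
\dot\phi(t)\le\frac{\phi(t)-\phi(s)}{t-s}+n.\label{conc2}
\end{gather}

\subsection{a maximum principle}

The following is a form of the localization argument in \cite{Chen}. It will matter that $K$ depends on neither $v$ nor $s$.

\begin{lem}\label{l-max}
Let $g(t)$ be a \KR flow on $M\times[t_0,t_1]$, complete for every $t\in[t_0,t_1]$. Given a compact set $K_0$ and constants $A,\e>0$, there is a compact set $K$ with the following property. Let $s\in[t_0,t_1)$, and let $v$ be a function on $M\times[s,t_1]$ which is $C^2$ in space and $C^1$ in time. Suppose that $v(s)\le0$ on $K$, and that on $K\times(s,t_1]$
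\[
\Box v\le0\ \text{ where }v>0,\qquad \Box v\le-v^2\ \text{ where }v\ge A .
\]
Then $v\le\e$ on $K_0\times[s,t_1]$.
\end{lem}

\begin{proof}
Let $d(x,t)$ be the $g(t)$-distance from $x$ to a fixed point. For each $L$ the set $\{d\le L\}\subset M\times[t_0,t_1]$ is compact. Indeed, for $t$ near $t'$ the metric $g(t)$ is close to $g(t')$ on the compact ball $\{d(\cdot,t')\le L+1\}$, so this ball contains $\{d(\cdot,t)\le L\}$. By Theorem \ref{a-perelman}, $\Box d\ge-C_0$ in the barrier sense where $d\ge1$.

Take $L\ge1$ so large that $d\le L$ on $K_0\times[t_0,t_1]$, and let $K$ be the projection of $\{d\le2L\}$ to $M$. Let $\zeta=f(d/L)^4$, where $f$ is a fixed smooth nonincreasing function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Where $\zeta>0$ we have, in the barrier sense,
\[
\Box\zeta+2|\partial\zeta|^2/\zeta\le C\zeta^{1/2}/L
\]
with $C$ independent of $L$. Put $\e'=\e/(t_1-t_0)$, and suppose that $\zeta v-\e'(t-s)$ has a positive maximum. At the maximum point $t>s$, $v>0$ and $\partial(\zeta v)=0$, so
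\[
\e'\le\zeta\Box v+Cv\zeta^{1/2}/L\le\max\{CA/L,\ C^2/(4L^2)\},
\]
according as $v\le A$ or $v\ge A$. This is impossible if $L$ is large. Hence $\zeta v\le\e$.
\end{proof}

\subsection{the comparison principle}

\begin{thm}\label{t-comp}
Let $\phi$ be a solution and $\psi$ a subsolution of \eqref{ma} on $M\times(0,T)$, with $\chi=-\Ric(\Omega)$. Suppose that $\omega_\phi(t)$ is complete for every $t\in(0,T)$. Suppose also that $\phi(t)\to\phi_0$ and $\psi(t)\to\psi_0$ in $L^1_\loc$ as $t\to0$, and that $\psi_0\le\phi_0$ almost everywhere. Then $\psi\le\phi$.
\end{thm}

\begin{proof}
We may assume $T<\infty$.

\emph{Step 1: moving the initial time.} Fix $S\in(0,T)$ and $\delta\in(0,1)$. Put $t_0=\delta S$ and $T'=t_0+(1-\delta)T<T$. For $t_0<t<T'$ let $t'=(t-t_0)/(1-\delta)$ and
\[
\Psi(t)=(1-\delta)\psi(t')+\delta\phi(S)+n(t-t_0)\log(1-\delta).
\]
Then $\omega_\Psi(t)=(1-\delta)\omega_\psi(t')+\delta\omega_\phi(S)$ and $\dot\Psi(t)=\dot\psi(t')+n\log(1-\delta)$. So $\Psi$ is a subsolution. Since $R\ge-n/t$, the function $\phi-nt\log t$ is concave in $t$. Therefore, almost everywhere,
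\[
(1-\delta)\psi_0+\delta\phi(S)\le(1-\delta)\phi_0+\delta\phi(S)\le\phi(t_0)+m,\qquad m:=nt_0|\log\delta| .
\]
The left side is the $L^1_\loc$ limit of $\Psi(s)$ as $s\downarrow t_0$. Also $\ddb(\Psi(s)-\phi(s))\ge-\omega_\phi(s)$, and $\phi$ is smooth near time $t_0$. The sub-mean value inequality (Hartogs' lemma) now gives
\begin{equation}\label{hartogs}
\limsup_{s\downarrow t_0}\ \sup_K\,(\Psi(s)-\phi(s))\le m\qquad\text{for every compact set }K.
\end{equation}
We will show that $\Psi\le\phi+m$ on $M\times(t_0,T')$. Letting $\delta\to0$ then proves the theorem.

\emph{Step 2: averaging over rescalings.} Fix $t_0<t_1<t_2<T'$. Let $k\ge2$ be so large that $\lambda_0=1-1/k$ satisfies $t_0+(t_1-t_0)/\lambda_0\le t_2$. The measure
\[
d\mu=k\lambda_0^k\lambda^{-k-1}d\lambda\qquad\text{on }[\lambda_0,\infty)
\]
has total mass $1$ and mean $1$. For $t_0<s\le t\le t_1$ put $t_\lambda=s+(t-s)/\lambda\in[s,t_2]$ and
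\[
\bar\Psi(t)=\int\big[\lambda\Psi(t_\lambda)+n(t-s)\log\lambda\big]\,d\mu(\lambda).
\]
As $\Psi$ is smooth on $M\times[s,t_2]$, this function is $C^2$ in space and $C^1$ in time. Because $\int\lambda\,d\mu=1$ and $\int\lambda t_\lambda\,d\mu=t$, we have
\[
\bar\Psi(s)=\Psi(s),\qquad \omega_{\bar\Psi}(t)=\int\lambda\,\omega_\Psi(t_\lambda)\,d\mu .
\]
Let $\e>0$ and $v=\bar\Psi-\phi-m-\e$, and let $\Box$ refer to $\omega=\omega_\phi$. At a fixed point of $M\times(s,t_1]$ put
\[
y_\lambda=\dot\Psi(t_\lambda)+n\log\lambda-\dot\phi(t)\le\log\frac{(\lambda\omega_\Psi(t_\lambda))^n}{\omega(t)^n},\qquad I=\int e^{y_\lambda/n}d\mu .
\]
Then $\dot v=\int y_\lambda\,d\mu$. By the arithmetic-geometric mean inequality, $\Delta v=\tr_\omega\omega_{\bar\Psi}-n\ge nI-n$. The function $ne^{y/n}-n-y$ is nonnegative, and it is at least $\frac n2e^{y/n}-n$. Hence
\begin{equation}\label{absorb}
\Box v\le\min\Big\{0,\ n-\frac n2I\Big\}.
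\end{equation}

We now bound $v$ in terms of $I$. By \eqref{conc1},
\begin{align*}
\frac{v(t)-v(s)}{t-s}
&=\int\!\!\int_0^1\Big[\dot\Psi\Big(s+\frac{r(t-s)}{\lambda}\Big)+n\log\lambda-\dot\phi(s+r(t-s))\Big]dr\,d\mu(\lambda)\\
&\le\int\!\!\int_0^1y_{\lambda/r}\,dr\,d\mu(\lambda)=\int y_\lambda\,d\nu(\lambda),
\end{align*}
where $\nu$ is the image of $dr\,d\mu$ under $(r,\lambda)\mapsto\lambda/r$. This is a probability measure on $[\lambda_0,\infty)$ with density $\lambda^{-2}\int_{\lambda_0}^\lambda\lambda'\,d\mu(\lambda')\le\lambda^{-2}$. By Jensen's inequality,
\[
\int\Big[\frac{y_\lambda}n-(k-1)\log\lambda\Big]d\nu\le\log\int e^{y_\lambda/n}\lambda^{1-k}d\nu\le\log\frac I{k\lambda_0^k}.
\]
Since $\log\lambda$ is $\nu$-integrable, there is a constant $C_k$ depending only on $k$ such that
\begin{equation}\label{jensen}
v(t)-v(s)\le n(t-s)(\log I+C_k).
\end{equation}
At points where $v(s)\le0<v(t)$, this gives $I\ge e^{-C_k}e^{v/(nt_1)}$. By \eqref{absorb} there is therefore a constant $A=A(n,k,t_1)$ such that $\Box v\le-v^2$ wherever $v(s)\le0$ and $v\ge A$.

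\emph{Step 3: conclusion.} Let $K_0$ be compact, and let $K$ be given by Lemma \ref{l-max} for $\omega_\phi$ on $[t_0,t_1]$ and for $K_0,A,\e$. By \eqref{hartogs}, $v(s)\le0$ on $K$ if $s$ is close to $t_0$. For such $s$ the lemma gives $\bar\Psi\le\phi+m+2\e$ on $K_0\times[s,t_1]$.

Fix $t\in(t_0,t_1]$. The map $\Psi\colon[t_0,t_2]\to L^1(K_0)$ is continuous. As $k\to\infty$, the probability measures $\lambda\,d\mu$ concentrate at $\lambda=1$ and $\int\log\lambda\,d\mu\to0$. So $\bar\Psi(t)\to\Psi(t)$ in $L^1(K_0)$ when we first let $s\downarrow t_0$ and then let $k\to\infty$. Thus $\Psi(t)\le\phi(t)+m+2\e$ almost everywhere on $K_0$. Since $K_0,\e,t_1$ are arbitrary and both sides are continuous, $\Psi\le\phi+m$.
\end{proof}

\subsection{uniqueness}

\begin{thm}\label{t-unique}
Let $\omega_1(t),\omega_2(t)$ be complete \KR flows on $M\times(0,T)$. If they converge weakly to the same current $\omega_0$ as $t\to0$, then $\omega_1\equiv\omega_2$.
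\end{thm}

\begin{proof}
Fix $S\in(0,T)$, a volume form $\Omega$ and a Hermitian form $\hat\omega$. Let $\chi=-\Ric(\Omega)$ and $f_i=\log(\omega_i^n/\Omega)$. By \eqref{conc1}, $f_i(t)\ge f_i(S)+n\log(t/S)$ for $t\le S$. On compact sets $f_i\le C+n\tr_{\hat\omega}\omega_i$, and the positive forms $\omega_i(t)$ have locally bounded mass as $t\to0$ because they converge weakly. Hence $f_i\in L^1_\loc(M\times[0,T))$. Put
\[
\sigma=\omega_2(S)-S\chi,\qquad\phi_0=-\int_0^Sf_2\,dt,\qquad\phi_i(t)=\phi_0+\int_0^tf_i\,dt .
\]
Integrating $\partial_t\omega_2=\chi+\ddb f_2$ over $(0,S)$ gives $\omega_0=\sigma+\ddb\phi_0$. Integrating the equation for $\omega_i$ over $(0,t)$ then gives $\omega_i(t)=\sigma+t\chi+\ddb\phi_i(t)$ as currents. By elliptic regularity $\phi_i(S)$ is smooth, so $\phi_i$ is a smooth solution of \eqref{ma} on $M\times(0,T)$. Both solutions tend to $\phi_0$ in $L^1_\loc$. Applying Theorem \ref{t-comp} in both directions gives $\phi_1=\phi_2$.
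\end{proof}

\section{existence time and estimates}

From now on $(M^n,h_0)$ is a complete \K manifold with bounded curvature, with \K form $\eta$ and with holomorphic sectional curvature at most $H\ge0$. We write $B_r$ for the ball of radius $r$ about $0\in\C^n$, and $\omega_E=\ddb|z|^2$. We fix charts $\xi_x\colon B_2\to M$ and the constant $\kappa$ as in Theorem \ref{a-charts}, and usually omit pullbacks from the notation. Constants that depend on $h_0$ may depend on these charts.

\subsection{short time existence}

The next lemma involves no upper bound on either metric. In it $\sigma,\chi,\Omega$ are arbitrary.

\begin{lem}\label{l-local}
Let $\phi$ be a supersolution and $\psi$ a subsolution of \eqref{ma} on $\bar B_r\times[s,s']$. Suppose that $\omega_\phi\ge c\,\omega_E$ and $\psi(s)\le\phi(s)$. Then
\[
\psi\le\phi+(t-s)P+C(t-s)^2,\qquad P=-2n\log\Big(1-\frac{|z|^2}{r^2}\Big),\quad C=\frac{2n^2}{cr^2}.
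\]
In particular $\psi\le\phi+C(t-s)^2$ at the center. The same holds if $\psi$ is a subsolution only piecewise in $t$, is left continuous, and has finitely many jumps, all downward.
\end{lem}

\begin{proof}
We have $\ddb P\le 2nr^{-2}e^{P/n}\omega_E\le\frac Cne^{P/n}\omega_\phi$. Let $\e>0$ and $\delta=t-s+\e$. The function $\psi-\phi-\delta P-C\delta^2$ is negative at $t=s$ and near $\partial B_r$, and a downward jump keeps it negative. At a first zero we would have $\omega_\psi\le\omega_\phi+\delta\ddb P$ and
\[
P+2C\delta\le\dot\psi-\dot\phi\le n\log\Big(1+\frac{C\delta}ne^{P/n}\Big)\le P+C\delta,
\]
which is impossible. Now let $\e\to0$.
\end{proof}

\begin{prop}\label{p-short}
Given $\gamma\ge0$ and $\theta>0$, there is $T_0=T_0(h_0,\gamma,\theta)>0$ such that the following holds. For every \K form $\omega_0$ with $\tr_{\omega_0}\eta\le\theta$, the flow
\begin{equation}\label{twisted}
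\partial_t\omega=-\Ric(\omega)+\gamma\eta,\qquad\omega(0)=\omega_0
\end{equation}
has a smooth solution on $M\times[0,T_0)$ with $\omega(t)\ge\eta/(3\theta)$.
\end{prop}

\begin{proof}
We solve \eqref{ma} with $\sigma=\omega_0$, $\chi=\gamma\eta-\Ric(\eta)$, $\Omega=\eta^n$ and initial value $0$. The constants $C,C_i$ below depend only on $h_0,\gamma,\theta$. The constants $\Lambda$ may also depend on $\omega_0$ and on the chart or compact set under consideration. None of them depends on the time step. We require $T_0\le1$ to be so small that $\omega_0+t\chi\ge\eta/(2\theta)$ on $[0,T_0]$ and $e^{C_3T_0}\le2$, where $C_3$ is determined in Step 2.

Choose charts $\xi_\alpha$ whose centers form a locally finite set and for which the sets $\xi_\alpha(B_{1/8})$ cover $M$. The sets $\xi_\alpha(B_2)$ have uniformly bounded diameter, so they form a locally finite family. Let $\tau>0$ be small with $T_0/\tau$ an integer, and put $t_k=k\tau$. Starting from $v_0=0$, we construct smooth functions $v_k$ on $M$ such that
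\begin{equation}\label{induct}
\omega_k:=\omega_0+t_k\chi+\ddb v_k>0,\qquad\theta_k:=\sup_M\tr_{\omega_k}\eta\le e^{C_3t_k}\theta\le2\theta .
\end{equation}

\emph{Step 1: local flows.} Suppose that $v_k$ has been constructed. Let $\omega_B=-\ddb\log(1-|z|^2)$ on $B_1$. The form $\xi_\alpha^*\omega_k+\tau^2\omega_B$ is equivalent to $\omega_B$ and has bounded curvature. To see the latter, pull it back by automorphisms of $B_1$. These preserve $\omega_B$, and by the Cauchy estimates the pullbacks of $\xi_\alpha^*\omega_k$ are bounded in $C^2(B_{1/2})$. By Theorem \ref{a-shi} there is a complete \KR flow $\omega_\alpha(t)$ on $B_1\times[t_k,t_{k+1}]$ which starts from this form and is equivalent to $\omega_B$. In particular $\tr_{\omega_\alpha}\eta$ is bounded, and Theorems \ref{a-schwarz} and \ref{a-charts}(ii) give
\begin{equation}\label{localtrace}
\tr_{\omega_\alpha}\eta\le\frac{\theta_k}{1-H\theta_k\tau}\le(1+C\tau)\theta_k\le3\theta .
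\end{equation}
On $B_1\times[t_k,t_{k+1}]$ put
\[
\phi_{\alpha,k}=v_k\circ\xi_\alpha-\tau^2\log(1-|z|^2)+\int_{t_k}^t\log\frac{\omega_\alpha^n}{\eta^n}.
\]
Then $\omega_{\phi_{\alpha,k}}=\omega_\alpha+\gamma(t-t_k)\eta$, so by \eqref{localtrace}
\begin{equation}\label{almost}
\omega_{\phi_{\alpha,k}}\ge\frac\eta{3\theta},\qquad\dot\phi_{\alpha,k}\ge-C,\qquad0\le\log\frac{\omega^n_{\phi_{\alpha,k}}}{\eta^n}-\dot\phi_{\alpha,k}\le C\tau .
\end{equation}
Thus $\phi_{\alpha,k}$ is a subsolution and $\phi_{\alpha,k}+C\tau(t-t_k)$ is a supersolution.

Suppose that $\xi_\alpha(z)=\xi_\beta(z')$ with $|z|,|z'|\le1/2$. Lifting radial paths gives a holomorphic map $\Gamma$ from the closed ball of radius $1/(8\kappa)$ about $z$ into $B_{3/4}$, with $\Gamma(z)=z'$ and $\xi_\beta\circ\Gamma=\xi_\alpha$. On this ball $\phi_{\alpha,k}$ and $\phi_{\beta,k}\circ\Gamma$ differ by at most $\tau^2$ at time $t_k$. Lemma \ref{l-local} and symmetry give
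\begin{equation}\label{overlap}
|\phi_{\alpha,k}(z,t)-\phi_{\beta,k}(z',t)|\le C_1\tau^2,\qquad t\in[t_k,t_{k+1}].
\end{equation}

\emph{Step 2: patching.} Let $A=8(C_1+2)$. For $x\in M$ and $t\in(t_k,t_{k+1}]$, let $V(x,t)$ be the regularized maximum with parameter $\tau^2$ (Theorem \ref{a-richberg}) of the finitely many numbers
\[
\phi_{\alpha,k}(z,t)-A\tau^2|z|^2,\qquad\text{where }\xi_\alpha(z)=x,\ |z|<1/2 .
\]
Put $V(\cdot,0)=0$ and $v_{k+1}=V(\cdot,t_{k+1})$. There is always an entry with $|z|<1/8$. By \eqref{overlap} it exceeds every entry with $|z|\ge3/8$ by at least $2\tau^2$. The latter entries therefore do not affect $V$, and $v_{k+1}$ is smooth. Moreover
\begin{equation}\label{close}
|V\circ\xi_\alpha-\phi_{\alpha,k}|\le C_2\tau^2\qquad\text{on }\bar B_{1/2}\times[t_k,t_{k+1}].
\end{equation}
At each point, $\omega_{k+1}$ dominates a convex combination of the forms
\[
\omega_{\phi_{\alpha,k}}(t_{k+1})-A\tau^2\omega_E\ge(1-C\tau^2)\,\omega_\alpha(t_{k+1}).
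\]
The function $\omega\mapsto\tr_\omega\eta$ is convex and decreasing. So \eqref{localtrace} gives $\theta_{k+1}\le(1+C_3\tau)\theta_k$, and \eqref{induct} holds for $k+1$. This defines $V$ on $M\times[0,T_0]$.

\emph{Step 3: compactness.} On $\bar B_{1/2}$ put $\phi^\pm_\alpha=\phi_{\alpha,k}\pm2C_2k\tau^2$ for $t\in(t_k,t_{k+1}]$, including $t=0$ when $k=0$. By \eqref{close}, $\phi_\alpha^-$ jumps only downward and $\phi_\alpha^+$ only upward. Both differ from $V$ by at most $C(t\tau+\tau^2)$. The function $\Lambda t$ is a supersolution on $\bar B_{1/2}$ if $\Lambda$ is large. Comparing it with $\phi_\alpha^-$ by Lemma \ref{l-local}, and using \eqref{almost} for the lower bound, we get
\begin{equation}\label{upper}
-Ct_k\le v_k\le\Lambda t_k\qquad\text{on compact sets.}
\end{equation}

For $\lambda\in[1/2,1]$ write $\phi_\lambda(t)=\lambda\phi(t/\lambda)+nt\log\lambda$. Since $\omega_{\phi_\lambda}(t)=(1-\lambda)\omega_0+\lambda\omega_\phi(t/\lambda)$, this operation takes subsolutions to subsolutions. Divide $[0,\lambda T_0]$ at the points $t_j$ and $\lambda t_j$. This gives at most $2T_0/\tau$ intervals, each of length at most $\tau$. On each interval and in each $\bar B_{1/2}$, the function $V_\lambda$ is within $C\tau^2$ of a subsolution, and $V$ is within $C\tau^2$ of a supersolution whose form is at least $\eta/(3\theta)$. Apply Lemma \ref{l-local} on balls of radius $1/4$ centered in $B_{1/8}$. It shows that $\sup_M(V_\lambda-V)$ increases by at most $C\tau^2$ over each interval. Hence $V_\lambda\le V+C\tau$. Taking $\lambda=k/(k+1)$ and $t=t_k$ with $k\ge1$, we obtain
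\[
v_{k+1}-v_k\le\frac{v_{k+1}}{k+1}+nk\tau\log\Big(1+\frac1k\Big)+C\tau\le\Lambda\tau\qquad\text{on compact sets.}
\]
The same bound holds for $k=0$ by \eqref{upper}. With \eqref{close} and $\dot\phi_{\alpha,k}\ge-C$, it gives
\[
|V(t)-V(t')|\le\Lambda(|t-t'|+\tau)\qquad\text{on compact sets.}
\]
By \eqref{conc2} for the complete flow $\omega_\alpha$, it also gives $\dot\phi_{\alpha,k}(t_{k+1})\le\Lambda$ on $B_{1/2}$. This bounds the volume form of $\omega_\alpha(t_{k+1})$. Together with \eqref{localtrace} it yields $\omega_{\phi_{\alpha,k}}(t_{k+1})\le\Lambda\eta$ on $B_{1/2}$. So $\phi_{\alpha,k}(t_{k+1})$ is bounded and has bounded Laplacian on $B_{1/2}$, and is therefore uniformly Lipschitz on $B_{1/4}$.

By the Arzel\`a-Ascoli argument, $V$ converges locally uniformly along a sequence $\tau\to0$. The limit $u$ is locally Lipschitz on $M\times[0,T_0]$ and $u(0)=0$. In the sense of currents,
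\begin{equation}\label{twosided}
\eta/(3\theta)\le\omega_u(t)\le\Lambda\eta\qquad\text{on compact sets.}
\end{equation}

\emph{Step 4: regularity.} We pass to the limit as in \cite{BS} and truncate the operator as in \cite{YW}. Fix $\alpha$ and work on $B_{1/4}$. Write $\omega_0+t\chi=\ddb(p_0+tp_1)$ with $p_0,p_1$ smooth, and put
\[
U=u+p_0+tp_1,\qquad U^\pm=\phi_\alpha^\pm+p_0+tp_1,\qquad f=p_1-\log\det\big((h_0)_\ijb\big).
\]
Then $U^\pm\to U$ uniformly, $U^-$ is upper semicontinuous, and $U^+$ is lower semicontinuous. By \eqref{almost}, with left derivatives in $t$,
\[
-C\tau\le\dot U^\pm-\log\det U^\pm_\ijb-f\le0 .
\]
For a large constant $N$, let $G$ be the $C^1$ function that equals $\log$ on $[1/N,N]$ and is affine on either side. For a Hermitian matrix $X$ put $F(X)=\tr G(X)$. Then $F\ge\log\det$ on positive matrices, and $F(U_\ijb)$ is a concave, uniformly elliptic function of the real Hessian of $U$. We claim that, for $t>0$ and in the viscosity sense,
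\begin{equation}\label{visc}
\dot U=F(U_\ijb)+f .
\end{equation}

Let $Q$ be smooth. If $U-Q$ has a strict local maximum at an interior point, then $U^--Q$ has local maxima converging to that point. At these maxima
\[
\dot Q\le\dot U^-\le F(U^-_\ijb)+f\le F(Q_\ijb)+f .
\]
If $U-Q$ has a strict local minimum, then $U^+-Q$ has local minima converging to it. At these minima $U^+_\ijb\ge Q_\ijb$ and
\[
\log\det U^+_\ijb+f-C\tau\le\dot Q\le\Lambda ,
\]
where the last inequality holds for small $\tau$ because $U$ is Lipschitz. The eigenvalues of $U^+_\ijb$ are bounded below by \eqref{almost}, so they lie in $[1/N,N]$ for an $N$ independent of $Q$ and $\tau$. Thus $\dot Q\ge F(Q_\ijb)+f-C\tau$ at these minima. Letting $\tau\to0$ proves the claim.

To include $t=0$, use Borel's lemma to choose a smooth function $U^0$ with $U^0(0)=p_0$ for which $E=\dot U^0-\log\det U^0_\ijb-f$ vanishes to infinite order at $t=0$. For small $t<0$, extend $U$ by $U^0$ and replace $f$ by $f+E$. The extended $f$ is smooth. For $N$ large, \eqref{visc} holds classically on $\{t\le0\}$, and hence in the viscosity sense across $t=0$. By Theorem \ref{a-reg}(i), $U$ has H\"older continuous derivatives $\dot U$ and $D^2U$. By \eqref{twosided} we may assume that the eigenvalues of $U_\ijb$ lie in $(1/N,N)$, where $F=\log\det$. So $U$ is smooth by Schauder theory. Therefore $u$ is a smooth solution of \eqref{ma} on $M\times[0,T_0)$, and $\omega_u$ is the required solution.
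\end{proof}

\subsection{existence time estimates}

\begin{defn}\label{d-pot}
A closed positive $(1,1)$-form or current $\omega_0$ has \emph{local potentials bounded by $b$} if for every $x\in M$ we can write $\xi_x^*\omega_0=\ddb p$ on $B_1$ with $|p|\le b$.
\end{defn}

By the local $\partial\bar\partial$-lemma with estimates, this holds for some $b$ whenever $\omega_0\le C\eta$. It is a weaker condition, since it survives the addition of $\ddb f$ for any bounded $f$ that keeps the form positive.

\begin{thm}\label{t-time}
Let $a>0$ and let $g_0\ge ah_0$ be a \K metric.
\begin{enumerate}
\item The flow \eqref{krf} has a unique complete solution on $M\times[0,T)$, where $T=\frac{2a}{(n+1)H}$, and $T=\infty$ if $H=0$. For each $S<T$ there is $c=c(n,a,H,S)>0$ such that
\[
g(t)\ge c\,h_0\qquad\text{on }M\times[0,S].
\]
\item If $g_0$ has local potentials bounded by $b$, then the complete solution exists on $M\times[0,aT_{h_0})$. For each $S<aT_{h_0}$ there is $c=c(h_0,a,b,S)>0$ such that $g(t)\ge ch_0$ on $M\times[0,S]$. For $0<s<S$ and $l\ge0$,
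\[
g(t)\le Ch_0,\qquad|\nabla^l\Rm(g(t))|\le C_l\qquad\text{on }M\times[s,S],
\]
where the constants depend only on $h_0,a,b,s,S$ and $l$.
\end{enumerate}
\end{thm}

Let $\omega_0$ be the \K form of $g_0$. In the rest of this subsection, \eqref{ma} is taken with $\sigma=\omega_0$, $\chi=-\Ric(\eta)$ and $\Omega=\eta^n$. Both parts of the theorem follow from one continuation criterion.

\begin{lem}\label{l-cont}
Let $\psi$ be a subsolution on $M\times[0,S]$ with $\psi(0)=0$ and $\omega_\psi\ge c_0\eta$. Suppose that every solution $u$ on $M\times[0,S']$, with $S'\le S$ and $u(0)=0$, satisfies $u\le\psi+C_0$. Then \eqref{krf} has a solution on $M\times[0,S]$ with $g(t)\ge ch_0$, where $c>0$ depends only on $n,a,H,S,c_0,C_0$.
\end{lem}

\begin{proof}
Let $\omega=\omega_u$ be a solution on $[0,S']$ for which $\Theta=\tr_\omega\eta$ is bounded. It is complete, so $u\ge\psi$ by Theorem \ref{t-comp}. If $\mu_i$ are the eigenvalues of $\omega_\psi$ with respect to $\omega$, then
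\[
\Box(u-\psi)\ge\sum_i(\mu_i-1-\log\mu_i)\ge\frac12\sum_i\mu_i-n\ge\frac{c_0}2\Theta-n .
\]
Theorem \ref{a-schwarz} gives $\Box\log\Theta\le H\Theta$. Let $A=2H/c_0$. The function $Z=\log\Theta-A(u-\psi)-nAt$ is bounded above and satisfies $\Box Z\le0$. By Theorem \ref{a-charts}(ii), $Z\le\log(n/a)$, and so
\[
\Theta\le\theta:=\frac na\,e^{A(C_0+nS)} .
\]
This bound is independent of $S'$. We can therefore apply Proposition \ref{p-short} with $\gamma=0$ repeatedly, advancing by $T_0/2$ each time, until we reach $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-time}]
By Theorem \ref{t-unique} complete solutions are unique, so it is enough to work on each interval $[0,S]$.

(1) Let $\gamma=H/2$ and $c_0=(a-(n+1)\gamma S)/n>0$. Consider a solution $\omega'$ of \eqref{twisted} whose initial value is $\omega_0-\gamma S\eta\ge(a-\gamma S)\eta$. Theorem \ref{a-schwarz} gives $\Box\Theta'\le\gamma\Theta'^2$ for $\Theta'=\tr_{\omega'}\eta$. As long as $\Theta'$ is bounded and $t\le S$, the maximum principle yields
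\[
\frac1{\Theta'}\ge\frac{a-\gamma S}n-\gamma t\ge c_0 .
\]
By repeated use of Proposition \ref{p-short}, such a solution exists on $[0,S]$, and $\omega'\ge c_0\eta$. Let $\psi=\int_0^t\log(\omega'^n/\eta^n)$. Then
\[
\omega_\psi=\omega'+\gamma(S-t)\eta,\qquad\text{so}\qquad\omega'\le\omega_\psi\le(1+\gamma S/c_0)\,\omega' .
\]
Thus $\psi$ is a subsolution, and $\psi+C_1t$ is a supersolution for $C_1=n\log(1+\gamma S/c_0)$. Let $u$ be a solution with $u(0)=0$. By Lemma \ref{l-local} in each chart, $\sup_M(u-\psi-C_1t)$ increases by at most $C\delta^2$ over any time interval of length $\delta$. Subdividing shows that $u\le\psi+C_1t$. Now apply Lemma \ref{l-cont} with $C_0=C_1S$.

(2) Let $\eta(t)$ be the bounded curvature flow starting from $\eta$. Then $\eta_a(t)=a\eta(t/a)$ is a \KR flow which is uniformly equivalent to $\eta$ on $[0,S]$. The function $\psi=\int_0^t\log(\eta_a^n/\eta^n)$ is bounded. It is a subsolution because
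\[
\omega_\psi=\eta_a(t)+(\omega_0-a\eta)\ge\eta_a(t)\ge c_0\eta .
\]
In the chart $\xi_x$, let $p$ be as in Definition \ref{d-pot} and put
\[
\phi=b-p+(1+C_1t)|z|^2+C_2t .
\]
Then $\omega_\phi=(1+C_1t)\omega_E+t\chi$. For suitable $C_1,C_2$ depending only on $h_0$ and $S$, we have $\omega_\phi\ge\omega_E$ and $\phi$ is a supersolution. Since $\phi(0)\ge0$, Lemma \ref{l-local} on $\bar B_{1/2}$ gives $u(x,t)\le2b+C$ for every solution with $u(0)=0$. Lemma \ref{l-cont} now gives existence and the lower bound. By \eqref{conc2}, $\dot u\le u/t+n$, so the volume form is bounded above on $[s/2,S]$. With the lower bound this gives $g(t)\le Ch_0$ there. The curvature estimates follow from Theorem \ref{a-reg}(ii).
\end{proof}

The Fubini-Study form $\eta=\ddb\log(1+|z|^2)$ on $\mathbb{CP}^n$ has $H=2$, and its flow is $(1-(n+1)t)\eta$. So equality holds in \eqref{new1}. On $\mathbb{CP}^{n-1}\times\C$ with $n\ge2$, the product flow is the only complete one by Theorem \ref{t-unique}, and it ends at time $1/n=2/(nH)$.

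\subsection{an example}

The hypothesis on potentials in Theorem \ref{t-time}(2) cannot be dropped.

\begin{thm}\label{t-example}
For each $n\ge3$ there is a complete \K manifold $(M^n,h_0)$ with bounded curvature and $\Ric(h_0)\le-h_0$, so that $T_{h_0}=\infty$, which carries a \K metric $g_0\ge h_0$ with $T^*_{g_0}\le1$.
\end{thm}

\begin{proof}
First let $n=3$. For $(z,y)\in\C^2\times\C$ put $\ell=-\log|z|^2$ and $q=|y|^2|z|^6$. Let
\[
M=\{0<|z|<1,\ q<1\},\qquad\eta=\ddb\Phi,\qquad\Phi=-\ell-\log\ell-\log(1-q).
\]

\emph{The reference metric.} Write $\omega_{FS}=\ddb\log|z|^2$ and $\vartheta=dy-3y\,\partial\ell$. Then
\[
\eta=W\omega_{FS}+\frac{\ii\,\partial\ell\wedge\bar\partial\ell}{\ell^2}+\frac{|z|^6\ii\,\vartheta\wedge\bar\vartheta}{(1-q)^2},\qquad W=1+\frac1\ell+\frac{3q}{1-q}.
\]
So $\eta$ is K\"ahler, with determinant $W|z|^2\ell^{-2}(1-q)^{-2}$. The functions $-\log\ell$ and $-\log(1-q)$ are plurisubharmonic. So is $\log W$, because $W$ is a sum of functions whose logarithms are plurisubharmonic. Hence $\Ric(\eta)\le-\eta$. The functions $\log\ell$ and $\log(1-q)$ have bounded gradient, and $|\log\ell|+|\log(1-q)|$ is proper. Hence $\eta$ is complete.

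To bound the curvature, by the $U(2)\times U(1)$ symmetry it suffices to consider a point with $z=(e^{-\ell_0/2},0)$ and $y\ge0$. Let $q_0,W_0$ be the values of $q,W$ there, and put $\e=W_0^{-1/2}$. Note that $\e^2\le\min\{1,\ell_0,1-q_0\}$. Introduce coordinates $\zeta$ centered at the point by
\[
z=e^{\ell_0(\zeta_1-1)/2}(1,\e\zeta_2),\qquad yz_1^3=\sqrt{q_0}+(1-q_0)\zeta_3 .
\]
In these coordinates
\[
\frac\ell{\ell_0}=1-\operatorname{Re}\zeta_1-\frac{\log(1+\e^2|\zeta_2|^2)}{\ell_0},\qquad q=\big|\sqrt{q_0}+(1-q_0)\zeta_3\big|^2(1+\e^2|\zeta_2|^2)^3 .
\]
The functions $\ell/\ell_0$ and $(1-q)/(1-q_0)$ equal $1$ at $\zeta=0$, and their derivatives of each order at $\zeta=0$ are bounded independently of the point. Also $-\ell$ differs from $\log(1+\e^2|\zeta_2|^2)$ by a pluriharmonic function. So the derivatives of the metric at $\zeta=0$ are uniformly bounded, and the metric there is $\operatorname{diag}(1/4,1,1)$. The curvature is therefore bounded, and $T_{h_0}=\infty$ by Theorem \ref{a-shi}.

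\emph{The initial metric.} Let $\omega_0=\eta+\omega_E=\ddb\phi_0$, where $\phi_0=\Phi+|z|^2+|y|^2$. Suppose there is a complete solution $\omega(t)$ on $M\times[0,T]$ with $T>1$. Then $\phi=\phi_0+\int_0^t\log\det g$ solves \eqref{ma} with $\sigma=\chi=0$ and $\Omega=\omega_E^3$.

For $0\le t\le1$ consider
\[
\psi=-(1-t)\ell-\log\ell+|y|^2-t .
\]
It is strictly plurisubharmonic, and $\det\psi_\ijb=(1-t+1/\ell)|z|^{-4}\ell^{-2}$. Hence
\[
\log\det\psi_\ijb\ge2\ell-3\log\ell\ge\ell-1=\dot\psi .
\]
Since $\psi(0)\le\phi_0$, Theorem \ref{t-comp} gives
\begin{equation}\label{ex1}
\phi(1)\ge-\log\ell-1 .
\end{equation}

Next let $\Theta=\tr_\omega\omega_E$ and $w=t\dot\phi-(\phi-\phi_0)-3t$. Then $w\le0$ by \eqref{conc2}, and $\Box w=-\tr_\omega\omega_0\le-\Theta$. By Theorem \ref{a-schwarz}, $\Box\log\Theta\le0$. For $\delta>0$ the function $v=\log(\Theta/3)+\delta w$ therefore satisfies $v(0)\le0$ and $\Box v\le-3\delta e^v$. Lemma \ref{l-max} gives $v\le0$. Letting $\delta\to0$, we obtain
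\begin{equation}\label{ex2}
\omega(t)\ge\omega_E/3 .
\end{equation}

Finally consider the ray $\{(s,0,0):0<s\le1/2\}$, which leaves every compact subset of $M$. The discs $\{(s,z_2,0):|z_2|\le1/2\}$ lie in $M$, and their boundaries lie in one compact subset of $M$. Since $\phi(T)$ is plurisubharmonic, it is bounded above on the ray. By \eqref{conc2} and \eqref{ex1}, on the ray
\[
\log\det g(T)\le\frac{\phi(T)-\phi(1)}{T-1}+3\le C+\frac{\log\ell}{T-1}.
\]
With \eqref{ex2} this gives $\omega(T)\le C|\log s|^{1/(T-1)}\omega_E$ there. The ray thus has finite length at time $T$, which contradicts completeness.

For $n>3$, take the product with the unit ball in $\C^{n-3}$, with coordinate $y'$. Add $-\log(1-|y'|^2)$ to $\Phi$, and add $|y'|^2$ to $\phi_0$ and to $\psi$. The same argument applies, with $n$ in place of the dimension $3$.
\end{proof}

\section{generalizations}

We now allow singular initial data. Parts (1) and (2) below apply in particular to the continuous Hermitian limits of \K metrics considered in \cite{CLT,CL}. Part (3) applies to every \K metric on $M$, complete or not, and is a higher dimensional version of the theorem of Giesen-Topping \cite{GT} for hyperbolic surfaces. The related results in \cite{HLT} and \cite[Theorem 1.4]{CL} assume an upper bound on the initial form, and those of Ganguly \cite{Gan} concern relatively compact Stein domains.

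\begin{thm}\label{t-currents}
Let $\omega_0$ be a closed positive $(1,1)$-current on $M$ with continuous local potentials. In each of the following cases there is exactly one complete \KR flow on $M\times(0,T)$ which converges weakly to $\omega_0$ as $t\to0$.
\begin{enumerate}
\item $\omega_0\ge a\eta$ with $a>0$, and $T=\frac{2a}{(n+1)H}$.
\item $\omega_0\ge a\eta$ with $a>0$, the local potentials of $\omega_0$ are bounded by some $b$, and $T=aT_{h_0}$.
\item The holomorphic sectional curvature of $h_0$ is at most $-k<0$, and $T=\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
Uniqueness is Theorem \ref{t-unique}. Put $a=0$ in case (3). By Theorem \ref{a-richberg} there are continuous functions $f_j$ with $|f_j|\le1/j$ such that
\[
\omega_{0,j}=\omega_0+\tfrac2j\eta+\ddb f_j\ge(a+\tfrac1j)\eta
\]
is smooth. In case (2) these forms have local potentials bounded independently of $j$. Theorem \ref{t-time} gives complete flows
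\[
\omega_j(t)=\omega_{0,j}+t\chi+\ddb u_j\qquad\text{on }[0,T),
\]
where $\chi=-\Ric(\eta)$ and $u_j=\int_0^t\log(\omega_j^n/\eta^n)$.

Fix $S<T$. We have $\omega_j(t)\ge ct\eta$ on $(0,S]$ with $c$ independent of $j$. In cases (1) and (2) this follows from Theorem \ref{t-time}. In case (3), $\Theta=\tr_{\omega_j}\eta$ is bounded on $[0,S]$ and satisfies $\Box\Theta\le-\frac k2\Theta^2$, so $\Theta\le2/(kt)$. In all cases it follows that $u_j\ge nt\log t-Ct$.

In a fixed chart, $\omega_{0,j}$ and $\omega_0$ have potentials $p_j$ and $p$ with $p_j\to p$ uniformly on $\bar B_1$. Given $\e>0$, mollification provides a smooth strictly plurisubharmonic function $q$ near $\bar B_1$ with $p<q<p+\e$ on $\bar B_1$. For suitable $C_1,C_2$ independent of $j$, the function $q-p_j+C_1t|z|^2+C_2t$ is a supersolution of the equation for $u_j$, and its form is at least $\ddb q$. By Lemma \ref{l-local}, for large $j$,
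\[
u_j\le2\e+C_\e t\qquad\text{on }B_{1/2}\times[0,S].
\]
By \eqref{conc2} the volume forms of $\omega_j$ are now locally bounded above for $t>0$. So the $\omega_j$ are uniformly equivalent to $\eta$ on compact subsets of $M\times(0,T)$. By Theorem \ref{a-reg}(ii), a subsequence converges smoothly to a flow $\omega(t)=\omega_0+t\chi+\ddb u(t)$. It is complete because $\omega(t)\ge ct\eta$. The two bounds on $u_j$ show that $u(t)\to0$ locally uniformly as $t\to0$, so $\omega(t)\to\omega_0$ weakly.
\end{proof}

\appendix
\section{}

Here we state the known results used above. The first is due to Shi \cite{Shi} and Chau-Li-Tam \cite[Corollary 2.2]{CLT}.

\begin{thm}\label{a-shi}
A complete \K metric $g_0$ with bounded curvature has a solution of \eqref{krf} on a maximal interval $[0,T_{g_0})$, $T_{g_0}>0$, which on each compact subinterval has bounded curvature and is uniformly equivalent to $g_0$. If $g_0$ is uniformly equivalent to a complete \K metric with bounded curvature and nonpositive Ricci curvature, then $T_{g_0}=\infty$.
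\end{thm}

The next result combines \cite[Lemma 8.3(a)]{Per} and \cite[Corollary 2.3(i)]{Chen}.

\begin{thm}\label{a-perelman}
Let $g(t)$ be a \KR flow on $M^n\times[t_0,t_1]$, complete at every time, and let $d$ be the $g(t)$-distance from a point. If $\Ric\le Kg$ on $\{d\le1\}$, then $\Box d\ge-C(n,K)$ on $\{d\ge1\}$ in the barrier sense. Moreover $R\ge-n/(t-t_0)$ on $M\times(t_0,t_1]$.
\end{thm}

Part (i) below follows from \cite{TY} (see also \cite{WY}), applied to the equivalent metric obtained by flowing for a short time. For part (ii), take an exhaustion function $\rho\ge0$ with bounded complex Hessian \cite{Shi,Tam} and consider $e^{-Ct}v-\e(\rho+C't)$.

\begin{thm}\label{a-charts}
Let $(M,\eta)$ be a complete \K manifold with bounded curvature.
\begin{enumerate}
\item[(i)] There is $\kappa\ge1$ such that for each $x\in M$ there is a locally biholomorphic map $\xi_x\colon B_2\to M$ with $\xi_x(0)=x$ and $\kappa^{-1}\omega_E\le\xi_x^*\eta\le\kappa\omega_E$.
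\item[(ii)] Let $\omega(t)\ge c\eta$, $t\in[0,S]$, be a smooth family of \K forms. If $v$ is smooth and bounded above, $v(0)\le0$, and $\Box v\le Cv$ where $v>0$, then $v\le0$.
\end{enumerate}
\end{thm}

The following is the parabolic Schwarz lemma, with the curvature term estimated by Royden's lemma \cite{Roy}.

\begin{thm}\label{a-schwarz}
Let $\eta$ be a \K form whose curvature satisfies $R(X,\bar X,X,\bar X)\le H|X|^4$ for all $(1,0)$-vectors $X$, where $H\in\mathbb R$. If $\omega(t)$ are \K forms with $\partial_t\omega=-\Ric(\omega)+\gamma\eta$, then $\Theta=\tr_\omega\eta$ satisfies
\[
\Box\Theta\le\frac H2\Theta^2+\Big(\frac H2-\gamma\Big)|\eta|_\omega^2-\frac{|\partial\Theta|_\omega^2}\Theta .
\]
In particular, if $\gamma=0$ and $H\ge0$, then $\Box\Theta\le H\Theta^2$ and $\Box\log\Theta\le H\Theta$.
\end{thm}

We use the Evans-Krylov theorem for viscosity solutions \cite{LW}, and the interior estimates of Sherman-Weinkove \cite{SW}.

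\begin{thm}\label{a-reg}
\begin{enumerate}
\item[(i)] Let $F$ be concave and uniformly elliptic, and let $f$ be smooth. A continuous viscosity solution of $\dot U=F(D^2U)+f$ is locally of class $C^{2+\alpha,1+\alpha/2}$ for some $\alpha>0$.
\item[(ii)] If a \KR flow satisfies $N^{-1}\omega_E\le\omega(t)\le N\omega_E$ on $B_r\times[s,S]$, then for $s'>s$ its derivatives of each order on $B_{r/2}\times[s',S]$ are bounded in terms of $n,N,r,s'-s$ and the order.
\end{enumerate}
\end{thm}

Finally, see \cite[Chapter I, Lemma 5.18 and Theorem 5.21]{Dem} for the regularized maximum and for Richberg's theorem. The latter is proved by local patching, which applies equally to local potentials.

\begin{thm}\label{a-richberg}
\begin{enumerate}
\item[(i)] For $\delta>0$ there are smooth, convex, symmetric functions $M_\delta(x_1,\dots,x_m)$, $m\ge1$, whose first partial derivatives are nonnegative with sum $1$, such that $\max\le M_\delta\le\max+\delta$. A variable that is at least $2\delta$ below the maximum can be omitted without changing $M_\delta$.
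\item[(ii)] Let $\eta$ be a \K form and let $\omega_0\ge a\eta$, $a\ge0$, be a closed current with continuous local potentials. For each $\e>0$ there is a continuous function $f$ with $|f|\le\e$ such that $\omega_0+2\e\eta+\ddb f$ is smooth and is at least $(a+\e)\eta$.
\end{enumerate}
\end{thm}

\end{document}
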